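\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ah}{\widehat{A}}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Non-removable Singularities of Ricci-flat Metrics]
{Non-removable Singularities of Uniformly Euclidean Ricci-flat Metrics on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed simply connected $8$-manifold with a uniformly Euclidean
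metric that is smooth and Ricci-flat outside a single point, although the manifold
has no smooth metric of non-negative scalar curvature for any smooth structure.
Hence the removability assertion in Schoen's conjecture on singular metrics fails
in every dimension $n\geq 8$, even if Ricci-flatness is assumed from the start.
Moreover, the scalar curvature of any uniformly Euclidean smoothing of this metric
is unbounded from below. The example is a Calabi--Yau fourfold with one Brieskorn
singularity. Its link is the standard $7$-sphere, and collapsing its Milnor fibre
raises the $\Ah$-genus from $2$ to $3$.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and statement of main results}
%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $M$ be a closed smooth manifold with a smooth background metric $g_0$.
A measurable Riemannian metric $g$ on $M$ is \emph{uniformly Euclidean}, or an
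\emph{$L^\infty$-metric}, if
\begin{equation}\label{UE}
\Lambda^{-1}g_0\leq g\leq \Lambda g_0
\end{equation}
almost everywhere, for some $\Lambda\geq 1$. Suppose that $M$ has non-positive
Yamabe invariant, that is, $M$ has no smooth metric of positive scalar curvature.
Suppose further that $g$ is smooth, with scalar curvature $R_g\geq 0$, outside a
closed submanifold $S$ of codimension at least three. A conjecture of Schoen
\cite[Conjecture 1.5]{LM} then makes two assertions.
\begin{enumerate}
\item[(I)] The metric $g$ is Ricci-flat on $M\setminus S$.
\item[(II)] The singularities of this Ricci-flat metric are removable.
\end{enumerate}
Cecchini, Frenck and Zeidler \cite{CFZ} disproved (I), and thereby the conjecture,
in dimensions $n\geq 8$. Their counterexamples have positive scalar curvature.
They leave open the regularity problem (II): if $g$ \emph{is} Ricci-flat on
$M\setminus S$, must it extend smoothly, at least after a change of the smooth
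structure along $S$?

Our first result gives a negative answer. The singularity cannot be removed even
by changing the metric and the smooth structure on the whole manifold.

\begin{thm}\label{main1}
There are a closed simply connected smooth $8$-manifold $M$, a point $p\in M$,
and a uniformly Euclidean metric $g$ on $M$ with the following properties.
\begin{enumerate}
\item[(i)] The metric $g$ is smooth and Ricci-flat on $M\setminus\{p\}$.
\item[(ii)] No smooth manifold homeomorphic to $M$ has a smooth metric of
non-negative scalar curvature.
\end{enumerate}
For every $n>8$, the manifold $M\times T^{n-8}$ has a uniformly Euclidean metric
that is smooth and Ricci-flat outside a submanifold of codimension $8$, but it has
no smooth metric of non-negative scalar curvature.
\end{thm}

A standard approach to removability is to regularize the metric, for instance by
the Ricci de Turck flow, while keeping a lower bound on scalar curvature. Our
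second result shows that no such bound can be kept, although the initial metric
is Ricci-flat.

\begin{thm}\label{main2}
For the space $(M,g)$ constructed in Theorem \ref{main1}, let $g_j$ be smooth metrics on $M$
that satisfy \eqref{UE} with a common constant $\Lambda$ and converge to $g$ in
$C^\infty_{\mathrm{loc}}(M\setminus\{p\})$. Then
\[
\liminf_{j\to\infty}\int_M (R_{g_j})_-^4\,dv_{g_j}>0,
\qquad \lim_{j\to\infty}\,\min_M R_{g_j}=-\infty .
\]
\end{thm}

A variant with $24$ singular points lives on a manifold that does not even admit
almost non-negative Ricci curvature, see Theorem \ref{almost}. Our last result
gives isolated singularities in arbitrarily high dimension.

\begin{thm}\label{main3}
For every $n\geq 6$ with $n\equiv 2 \bmod 4$, some closed simply connected
$n$-manifold has a uniformly Euclidean metric that is smooth and Ricci-flat outside
one point and has unbounded curvature. If $n\equiv 2\bmod 8$, the manifold can be
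chosen with non-positive Yamabe invariant.
\end{thm}

Schoen's conjecture was proved in dimension three by Li and Mantoulidis \cite{LM},
and Kazaras \cite{Kaz} treated assertion (I) in dimension four. The Ricci de Turck
flow was applied to continuous metrics by Lee and Tam \cite{LT}, and to metrics
that are $L^\infty$-close to the Euclidean one by Burkhardt-Guim \cite{BG}.
Dai, Wang, Wang and Wei \cite{DWWW} proved both assertions for isolated
singularities on a large class of connected sums with a torus. For recent work on
non-isolated singularities we refer to Wang, Wang and Xie \cite{WWX} and to
Antonelli and Sz\'ekelyhidi \cite{AS}.

The purely local version of (II) is known to be false. Indeed, the cones over the
non-round Einstein spheres of B\"ohm \cite{Bo} and of Boyer, Galicki and Koll\'ar
\cite{BGK} are Ricci-flat and uniformly Euclidean. The problem is to realize such a
singularity on a \emph{closed} Ricci-flat space whose underlying manifold has
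non-positive Yamabe invariant.

The analytic input is taken from the literature. We use the cone metrics of Liu,
Sano and Tasin \cite{LST}, and the theorem of Hein and Sun \cite{HS} on conical
Calabi--Yau metrics together with its later extensions. The idea that a metric on
the standard $7$-sphere can conceal a parallelizable filling of signature $224$
goes back to Gromov and Lawson \cite{GL3} and Carr \cite{Carr}, and an index defect
of this kind also underlies \cite{CFZ}. What is new here is a compact Calabi--Yau
variety in which this defect occurs, and the consequences above.

We do not decide (II) in dimensions $5$, $6$ and $7$. In these dimensions there is
no simply connected counterexample, since every closed simply connected manifold
has a metric of positive scalar curvature \cite{GL2}.

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometric preliminaries on uniformly Euclidean metrics}
%%%%%%%%%%%%%%%%%%%%%%%%%%

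We first fix the class of singular spaces that will appear.

\begin{defn}\label{conical}
Let $X$ be a compact connected metrizable space and $S\subset X$ a finite set,
such that $X\setminus S$ is a smooth $n$-manifold with a smooth metric $g$. We call
$g$ \emph{conical} at $p\in S$, with link the closed Riemannian manifold $(L,g_L)$,
if the following holds. There is a homeomorphism $\Phi$ from a neighborhood of the
vertex of the cone over $L$ onto a neighborhood of $p$, which sends the vertex to
$p$ and is a diffeomorphism elsewhere, such that for some $\gamma>0$ and all $k\geq 0$
\begin{equation}\label{asymp}
|\nabla^k_{g_C}(\Phi^*g-g_C)|_{g_C}=O(r^{\gamma-k}),
\qquad g_C:=dr^2+r^2g_L .
\end{equation}
\end{defn}

\begin{lem}\label{chart}
Suppose that $g$ is conical at every point of $S$ and that all links are
diffeomorphic to the standard sphere $S^{n-1}$. Then the smooth structure of
$X\setminus S$ extends to $X$ in such a way that $g$ is uniformly Euclidean. Call
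the resulting manifold $M$. If $S\neq\varnothing$ and $n\geq 6$, then for every
homotopy $n$-sphere $\Theta$ another such extension is diffeomorphic to $M\#\Theta$.
\end{lem}

\begin{proof}
At each $p\in S$ choose a diffeomorphism $\phi:S^{n-1}\to L$, and take
$x\mapsto\Phi(|x|,\phi(x/|x|))$, for $x\in\R^n$ near $0$, as a chart around $p$.
In this chart $g=dr^2+r^2\phi^*g_L+O(r^\gamma)$. Since $\phi^*g_L$ is comparable to
the round metric, \eqref{UE} follows.

Replacing $\phi$ at one point by $\phi\circ\psi$, with
$\psi\in\mathrm{Diff}^+(S^{n-1})$, changes $M$ by the connected sum with the
corresponding twisted sphere. By the $h$-cobordism theorem, every homotopy sphere
of dimension $n\geq 6$ is a twisted sphere.
\end{proof}

The next two lemmas bound the number of parallel spinors by the topology. In the
first one we allow $S=\varnothing$.

\begin{lem}\label{forms}
Let $M$ be a closed connected oriented manifold of dimension $n\geq 3$, and let $g$
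be a uniformly Euclidean metric that is smooth outside a finite set $S$. Then the
space of parallel $2$-forms on $(M\setminus S,g)$ has dimension at most $b_2(M)$.
\end{lem}

\begin{proof}
Let $\beta$ be parallel. Then $\beta$ and $*_g\beta$ are closed on $M\setminus S$,
and they are bounded with respect to $g_0$ by \eqref{UE}. Choose cutoff functions
$0\le \chi_\delta\le 1$ that vanish near $S$, tend to $1$ on $M\setminus S$, and satisfy
$\|d\chi_\delta\|_{L^1}=O(\delta^{n-1})$. Multiplying test forms by $\chi_\delta$
shows that both forms are closed on $M$ in the sense of distributions.

We obtain a linear map $\beta\mapsto[\beta]\in H^2(M;\R)$. If $[\beta]=0$, then
Hodge theory for $g_0$ gives $\beta=d\theta$ with $\theta\in W^{1,2}$.
Approximating $\theta$ in $W^{1,2}$ by smooth forms, we find
\[
\int_M|\beta|_g^2\,dv_g=\int_M d\theta\wedge *_g\beta=0 .
\]
Hence the map is injective.
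\end{proof}

Recall that the half-spinor bundles $\mathbb S^\pm$ of a Riemannian spin
$8$-manifold are real of rank $8$.

\begin{lem}\label{triality}
In the setting of Lemma \ref{forms}, let $M$ be spin of dimension $8$. If
$\mathbb S^+$ has three linearly independent parallel sections over
$(M\setminus S,g)$, then $b_2(M)\geq 3$.
\end{lem}

\begin{proof}
The half-spin representation maps the simple Lie algebra
$\Lambda^2\R^8=\mathfrak{spin}(8)$ non-trivially, hence injectively, to the skew
endomorphisms of an $8$-dimensional space. Both sides have dimension $28$. This
gives a parallel isomorphism $\Lambda^2T^*\cong\Lambda^2\mathbb S^+$ over
$M\setminus S$.

Since $M\setminus S$ is connected, independent parallel spinors
$\psi_1,\psi_2,\psi_3$ are independent at each point. The products
$\psi_i\wedge\psi_j$, $i<j$, therefore define three independent parallel $2$-forms.
Now apply Lemma \ref{forms}.
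\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Brieskorn singularities and Ricci-flat cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Topology of the link and existence of cone metrics}

Let $m\geq 3$, and let $a=(a_0,\dots,a_m)$ be integers with
$2\leq a_0\leq\dots\leq a_m$. We set
\[
f_a(w)=\sum_{i=0}^m w_i^{a_i},\qquad C_a=f_a^{-1}(0)\subset\C^{m+1}.
\]
The link is $\Sigma_a=C_a\cap\{|w|=\varepsilon\}$. The Milnor fibre is
$F_a=f_a^{-1}(t)\cap\{|w|\leq\varepsilon\}$, for sufficiently small $t\neq 0$,
with its complex orientation. Let $I_a$ be the set of $j\in\Z^{m+1}$ with
$0<j_i<a_i$ for all $i$, and put
\[
s(j)=\sum_{i=0}^m\frac{j_i}{a_i},\qquad
\Delta_a(\tau)=\prod_{j\in I_a}\bigl(\tau-e^{2\pi\sqrt{-1}\,s(j)}\bigr)\in\Z[\tau].
\]
The following facts are due to Pham, Brieskorn, Milnor and Levine, see \cite{Br}
and \cite[\S\S 5--9]{Mi}.

\begin{thm}\label{brieskorn}
\begin{enumerate}
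\item[(i)] $F_a$ is parallelizable and $(m-1)$-connected. Its boundary is
diffeomorphic to $\Sigma_a$ and its interior to $f_a^{-1}(1)$.
\item[(ii)] $\Sigma_a$ is a homotopy sphere if and only if $\Delta_a(1)=\pm1$.
\item[(iii)] Let $m=4$ and let $\Sigma_a$ be a homotopy sphere. Then
$\sign F_a=\sum_{j\in I_a}(-1)^{\lfloor s(j)\rfloor}$, and $\Sigma_a$ is the
standard $7$-sphere if and only if $224$ divides $\sign F_a$.
\item[(iv)] Let $m$ be odd and let $\Sigma_a$ be a homotopy sphere. If
$\Delta_a(-1)\equiv\pm1\bmod 8$, then $\Sigma_a$ is the standard sphere.
\end{enumerate}
\end{thm}

Sufficient conditions for $\Sigma_a$ to be Sasaki--Einstein were found in
\cite{BGK}, and by Ghigi and Koll\'ar \cite{GK} for pairwise coprime exponents. We
need the sharp criterion of Liu, Sano and Tasin \cite{LST}, which holds for
arbitrary exponents.

\begin{thm}[\cite{LST}]\label{cone}
Suppose that
\begin{equation}\label{SE}
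1<\sum_{i=0}^m\frac1{a_i}<1+\frac{m}{a_m}.
\end{equation}
Then $C_a$, with its weighted $\C^*$-action, is a K-polystable Fano cone and carries
a Ricci-flat K\"ahler cone metric. Its link is a Sasaki--Einstein manifold
diffeomorphic to $\Sigma_a$.
\end{thm}

The first inequality in \eqref{SE} says that the normal Gorenstein singularity
$C_a$ is canonical.

\subsection{Two choices of exponents}

We use the classical fact that $1-\zeta$ is an algebraic unit whenever $\zeta$ is
a root of unity whose order has two distinct prime factors.

\begin{prop}\label{seven}
The exponents $a=(2,3,5,7,12)$ satisfy \eqref{SE}. Moreover $\sign F_a=224$, and
$\Sigma_a$ is diffeomorphic to the standard $7$-sphere.
\end{prop}

\begin{proof}
We have $\sum 1/a_i=529/420$, which lies between $1$ and $1+4/12=560/420$. Each of
$5$ and $7$ is coprime to all the other exponents, so every root of $\Delta_a$ has
order divisible by $35$. Hence the integer $\Delta_a(1)$ is a unit, and $\Sigma_a$
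is a homotopy sphere. The signature is computed in the Appendix. The last claim
follows from Theorem \ref{brieskorn} (iii).
\end{proof}

\begin{prop}\label{odd}
Let $m\geq 3$ be odd, and let $a=(m,\dots,m,m+1,m+2)$, with $m-1$ entries equal
to $m$. Then \eqref{SE} holds and $\Sigma_a$ is diffeomorphic to the standard
$(2m-1)$-sphere.
\end{prop}

\begin{proof}
The identity
\[
\sum_{i=0}^m\frac1{a_i}=1+\frac1{m+2}-\frac1{m(m+1)}
\]
gives \eqref{SE}. The numbers $m$, $m+1$, $m+2$ are pairwise coprime. Thus the order
of each root of $\Delta_a$ is divisible by a prime factor of $m+1$ and by a prime
factor of $m+2$. As before, $\Sigma_a$ is a homotopy sphere.

To evaluate $\Delta_a(-1)$, write the root belonging to $j$ as $\zeta\eta$. Here
$\eta=e^{2\pi\sqrt{-1}j_m/(m+2)}\neq 1$, and $\zeta$ is determined by
$j'=(j_0,\dots,j_{m-1})$. The order of $-\zeta$ divides the even number $m(m+1)$, so
it is coprime to $m+2$. Therefore $1+\zeta\eta=1-(-\zeta)\eta$ is a unit unless
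$\zeta=-1$. Each $j'$ with $\zeta=-1$ contributes, up to sign, the factor
$\prod_\eta(1-\eta)=m+2$. A rational unit is $\pm1$, and so
\[
\Delta_a(-1)=\pm(m+2)^N,\qquad N=\#\{j' : \zeta=-1\}.
\]
The involution $j_i\mapsto a_i-j_i$ preserves the condition $\zeta=-1$. It has no
fixed point, because $a_0=m$ is odd. Hence $N$ is even, and $(m+2)^N$ is an odd
square, which is congruent to $1$ modulo $8$. Theorem \ref{brieskorn} (iv)
finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence and asymptotics of the Ricci-flat metrics}
%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Conical Calabi--Yau metrics}

We use the theorem of Hein and Sun in the following form.

\begin{thm}[\cite{HS,LX,LWX,CS}]\label{heinsun}
Let $(X_t)$ be a flat polarized projective family over a disc, with trivial relative
canonical sheaf. Suppose that $X_t$ is smooth for $t\neq 0$, and that $X_0$ is a
normal variety with a finite set $S$ of canonical singularities. Suppose that each
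germ $(X_0,p)$, $p\in S$, is biholomorphic to the germ at the vertex of a Ricci-flat
K\"ahler cone with smooth link. Then $X_0\setminus S$ carries a Ricci-flat K\"ahler
metric which is conical at each $p\in S$ in the sense of Definition \ref{conical},
with that cone as its model.
\end{thm}

We explain how the references combine. The metric is the one constructed by
Eyssidieux, Guedj and Zeriahi \cite{EGZ}. By Rong and Zhang \cite{RZ} and Donaldson
and Sun \cite{DS}, its completion is $X_0$, and it is the non-collapsed
Gromov--Hausdorff limit of the polarized Ricci-flat manifolds $X_t$. Hein and Sun
\cite{HS} prove the theorem for ``strongly regular'' cones. That hypothesis, which
our cones do not satisfy, serves to identify the metric tangent cone. By Li and Xu
\cite{LX} and Li, Wang and Xu \cite{LWX}, the tangent cone depends only on the germ,
and for the germ of a Ricci-flat K\"ahler cone it is that cone. Finally, Chiu and
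Sz\'ekelyhidi \cite{CS} prove \eqref{asymp} for every non-collapsed limit of polarized
K\"ahler--Einstein manifolds, at each point where the tangent cone has smooth link and
is isomorphic to the germ.

\subsection{Hypersurfaces with prescribed singularities}

\begin{lem}\label{poly}
Let $q_1,\dots,q_N$ be monic polynomials of degree $d$ in one variable. Suppose that
$q_i$ has exactly $k_i\geq 1$ multiple roots, all of the same multiplicity $e_i$.
For generic $c\in(\C^*)^N$ put
\[
P_t(z_0,\dots,z_N)=\sum_{i=1}^N c_i\,z_0^d\,q_i(z_i/z_0)-t\,z_0^d .
\]
Then $\{P_t=0\}\subset\CP^N$ is smooth for small $t\neq0$. For $t=0$ it has exactly
$k_1\cdots k_N$ singular points, all in the chart $z_0=1$. Around each of them there
are holomorphic coordinates in which $P_t=\sum_i w_i^{e_i}-t$.
\end{lem}

\begin{proof}
On $z_0=0$ we have $\partial_iP_t=d\,c_iz_i^{d-1}$ for $i\geq1$, so there is no
singular point there. In the chart $z_0=1$ a point is singular precisely if
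\[
q_i'(z_i)=0\ \text{ for all } i,\qquad \sum_i c_iq_i(z_i)=t .
\]
This happens for finitely many $t$ only. Choose $c$ such that $\sum c_iv_i\neq0$ for
each of the finitely many non-zero vectors $v$ whose entries $v_i$ are critical
values of $q_i$. Then for $t=0$ the singular points are exactly those for which every
$z_i$ is a multiple root of $q_i$. Near such a root, $c_iq_i$ is the $e_i$-th power
of a local coordinate.
\end{proof}

\subsection{The fourfolds}\label{fourfolds}

Let $Q$ be the quotient of $(\C^4\setminus 0)\times(\C^3\setminus0)$ by the action
\[
(\lambda,\mu)\cdot(z;x,y,u)=(\lambda z;\ \lambda^8\mu x,\ \lambda^{12}\mu y,\ \mu u)
\]
of $(\C^*)^2$. This is a smooth projective toric fivefold, namely a $\CP^2$-bundle
over $\CP^3$. Its anticanonical bundle has bidegree $(4+8+12,3)=(24,3)$, the sum of
the weights. For a form $b(z)$ of degree $24$ we consider the anticanonical
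hypersurface
\begin{equation}\label{weierstrass}
X(b)=\{\,y^2u=x^3+b(z)\,u^3\,\}\subset Q .
\end{equation}
At a point of $X(b)$ with $u=0$ we have $x=0$ and $y\neq 0$, so $X(b)$ is smooth
there. In the chart $u=1$ the singular points are given by $x=y=0$ and $b=db=0$.
Thus they correspond to the singular points of the surface $\{b=0\}\subset\CP^3$.

We apply Lemma \ref{poly} with $N=3$, $d=24$ and $(e_1,e_2,e_3)=(5,7,12)$. Any
$k_i\geq 1$ with $k_ie_i\leq24$ is allowed. We take
\[
(k_1,k_2,k_3)=(1,1,1)\quad\text{or}\quad(4,3,2),
\]
and write $k=k_1k_2k_3\in\{1,24\}$ and $X_t=X(P_t)$. The variety $X_0$ has exactly
$k$ singular points. Near each of them, after rescaling $y$, the family has the form
\begin{equation}\label{localmodel}
X_t=\{f_a=t\},\qquad a=(2,3,5,7,12).
\end{equation}

\begin{prop}\label{metric}
The variety $X_0$ has the structure of a closed smooth $8$-manifold $M_k$, extending
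that of its regular part. It carries a uniformly Euclidean metric $g$ which is
smooth and Ricci-flat outside the $k$ singular points.
\end{prop}

\begin{proof}
The family $(X_t)$ is flat, and it is polarized by an ample bundle on $Q$. Its
relative canonical sheaf is trivial by adjunction. The fibres are connected, since
they map onto $\CP^3$ with connected fibres. The hypersurface $X_0$ has isolated
singularities and is therefore normal. By \eqref{localmodel}, Proposition
\ref{seven} and Theorem \ref{cone}, the remaining hypotheses of Theorem
\ref{heinsun} hold, and all links are standard spheres. The claim follows from
Lemma \ref{chart}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Topology of the singular fourfolds}
%%%%%%%%%%%%%%%%%%%%%%%%%%

We first treat the smooth fibres and then remove the Milnor fibres. All manifolds
in this section are oriented by the complex structure.

\begin{lem}\label{smoothfibre}
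For small $t\neq0$, the manifold $X_t$ is simply connected and spin, with
$b_2(X_t)\leq2$ and $\Ah(X_t)=2$.
\end{lem}

\begin{proof}
Since $c_1(X_t)=0$, the manifold is spin and its $\Ah$-genus equals its Todd genus.
We have $\chi(\mathcal O_Q)=1$, and Serre duality on the fivefold $Q$ gives
$\chi(K_Q)=-1$. The exact sequence $0\to K_Q\to\mathcal O_Q\to\mathcal O_{X_t}\to0$
now yields
\[
\Ah(X_t)=\chi(\mathcal O_{X_t})=\chi(\mathcal O_Q)-\chi(K_Q)=2 .
\]

The forms $b$ that define smooth surfaces make up a connected set. By Ehresmann's
theorem, $X_t$ is thus diffeomorphic to $X=X(z_0^{24}+\dots+z_3^{24})$. The Zariski
open subset $\{z_0u\neq0\}$ of $X$ is
\[
U=\{\,y^2-x^3-z_1^{24}-z_2^{24}-z_3^{24}=1\,\}\subset\C^5,
\]
which is $3$-connected by Theorem \ref{brieskorn} (i). Since $\pi_1(U)\to\pi_1(X)$
is surjective, $X$ is simply connected.

The complement $X\setminus U$ has two irreducible components. One is
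$\{u=0\}\cong\CP^3$. The other is $\{z_0=0\}$, the smooth connected threefold over
$\CP^2$ defined by \eqref{weierstrass}. Hence
$H^2(X,U)\cong H_6(X\setminus U)\cong\Z^2$. This group maps onto $H^2(X)$, because
$H^2(U)=0$.
\end{proof}

\begin{prop}\label{topology}
The manifold $M_k$ is simply connected and spin, and
\[
b_2(M_k)\leq 2,\qquad \Ah(M_k)=2+k .
\]
\end{prop}

\begin{proof}
Choose disjoint closed Milnor balls $B_1,\dots,B_k$ around the singular points, in
the coordinates \eqref{localmodel}. Each $X_0\cap B_i$ is a compact smooth domain in
$M_k$ which is homeomorphic to the cone over $\Sigma_a$. It is contractible and has
simply connected boundary, so it is a smooth disc by the $h$-cobordism theorem.

For small $t$, Ehresmann's theorem identifies the parts of $X_0$ and $X_t$ outside
the balls, preserving orientations. Moreover $X_t\cap B_i=F_a$. Therefore
\begin{equation}\label{sum}
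X_t\cong M_k\,\#\,V_1\,\#\cdots\#\,V_k ,
\end{equation}
where each $V_i$ is obtained from $F_a$ by attaching a disc along the boundary.
The manifolds $V_i$ are $3$-connected. By \eqref{sum} and Lemma \ref{smoothfibre},
$M_k$ is simply connected and spin, with $b_2(M_k)\leq 2$.

Since $F_a$ is parallelizable and $H^4(V_i)\to H^4(F_a)$ is an isomorphism, we have
$p_1(V_i)=0$. In dimension $8$,
\[
\sign=\frac{7p_2-p_1^2}{45},\qquad \Ah=\frac{7p_1^2-4p_2}{5760}.
\]
With Proposition \ref{seven} we get $\Ah(V_i)=-\sign(F_a)/224=-1$. The $\Ah$-genus
is additive under connected sums, so \eqref{sum} gives $2=\Ah(M_k)-k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-removability of the singularities}
%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Non-existence of smooth metrics}

\begin{lem}\label{obstruction}
A closed connected spin $8$-manifold $N$ with $|\Ah(N)|\geq3$ and $b_2(N)\leq2$ has
no smooth metric of non-negative scalar curvature.
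\end{lem}

\begin{proof}
Orient $N$ so that $\Ah(N)\geq 3$. By the Atiyah--Singer index theorem,
$\mathbb S^+$ has at least three independent harmonic sections, for any metric. If
$R\geq0$, they are parallel by the Lichnerowicz formula $D^2=\nabla^*\nabla+R/4$.
This contradicts Lemma \ref{triality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $M=M_1$ with the metric $g$ of Proposition \ref{metric}, so that (i) holds.
Let $N$ be a smooth manifold homeomorphic to $M$. Stiefel--Whitney classes and Betti
numbers are homotopy invariants, and rational Pontryagin classes are topological
invariants by Novikov's theorem. Thus $N$ is spin, with $|\Ah(N)|=3$ and
$b_2(N)\leq2$, by Proposition \ref{topology}. Lemma \ref{obstruction} gives (ii).

Let $\ell=n-8\geq1$. The product of $g$ with a flat metric on $T^\ell$ is uniformly
Euclidean, and it is smooth and Ricci-flat outside $\{p\}\times T^\ell$. Suppose that
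$M\times T^\ell$ has a smooth metric $h$ with $R_h\geq0$. The fibres of the projection
to $T^\ell$ have non-zero $\Ah$-genus. By Gromov and Lawson \cite{GL1}, the spin
manifold $M\times T^\ell$ has no metric of positive scalar curvature, and hence $h$ is
Ricci-flat.

By Bochner's theorem the harmonic $1$-forms of $h$ are parallel. So the Albanese
map of $h$ is a fibre bundle over $T^\ell$, and it is locally the projection of a
Riemannian product. It induces an isomorphism of fundamental groups and, for a
suitable identification of the tori, is homotopic to the given projection. Its
fibre $N$ is therefore a closed Ricci-flat spin manifold which is homotopy
equivalent and cobordant to $M$. Thus $b_2(N)\leq2$ and $|\Ah(N)|=3$, contrary to
Lemma \ref{obstruction}.
\end{proof}

\subsection{Isolated singularities in higher dimensions}

\begin{proof}[Proof of Theorem \ref{main3}]
Write $n=2m$ with $m\geq3$ odd, and let $a$ be as in Proposition \ref{odd}. Apply
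Lemma \ref{poly} with $N=m+1$, $d=m+2$, all $k_i=1$, and the entries of $a$ as
multiplicities. We obtain a family of anticanonical hypersurfaces
$X_t\subset\CP^{m+1}$, smooth for small $t\neq 0$, such that $X_0$ has one singular
point, with germ $C_a$. Theorems \ref{cone} and \ref{heinsun} and Lemma \ref{chart}
turn $X_0$ into a smooth manifold $M$ with a uniformly Euclidean metric $g$ that is
Ricci-flat outside this point. As in \eqref{sum}, $M$ is a connected summand of
$X_t$. The latter is spin, and it is simply connected by the Lefschetz theorem.
Hence $M$ has both properties.

Suppose that the curvature of $g$ is bounded. By \eqref{asymp} the model cone is
then flat. Since its link is simply connected, $C_a\setminus\{0\}$ is
holomorphically isometric to $\C^m\setminus\{0\}$. By normality $C_a$ is then smooth
at the origin, which is false.

Finally let $n\equiv2\bmod 8$. The invariant $\alpha\in\Z_2$ of closed spin
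$n$-manifolds is additive under connected sums, it vanishes in the presence of
positive scalar curvature, and it is non-zero on some homotopy sphere $\Theta$,
see \cite{Hi}. So one of $M$ and $M\#\Theta$ has no smooth metric of positive scalar
curvature. By Lemma \ref{chart}, $g$ is uniformly Euclidean on both. Exotic spheres
are used in a similar way in \cite{CFZ}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curvature of smooth approximations}
%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove our second main result. Any smooth metric on $M_1$ has three harmonic
spinors, and we show that a lower bound on scalar curvature would make them
parallel in the limit.

\begin{proof}[Proof of Theorem \ref{main2}]
Norms are taken with respect to $g_j$. Suppose that
$\varepsilon_j:=\|(R_{g_j})_-\|_{L^4}\to0$ along a subsequence. Since $\Ah(M)=3$, we
can choose $L^2$-orthonormal harmonic sections $\psi_{j,1},\psi_{j,2},\psi_{j,3}$ of
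$\mathbb S^+$ for $g_j$. Let $\psi$ be one of them. By \eqref{UE}, the metrics $g_j$
satisfy a uniform Sobolev inequality. Applying it to $|\psi|$, and using the
Lichnerowicz formula and the inequalities of H\"older and Kato, we obtain
\[
\|\nabla\psi\|_{L^2}^2
\leq\frac{\varepsilon_j}{4}\,\|\psi\|_{L^{8/3}}^2
\leq C\varepsilon_j\bigl(\|\nabla\psi\|_{L^2}^2+1\bigr).
\]
Consequently
\begin{equation}\label{bounds}
\|\nabla\psi_{j,i}\|_{L^2}\to0,\qquad \|\psi_{j,i}\|_{L^{8/3}}\leq C .
\end{equation}

Over $M\setminus\{p\}$ we identify the spinor bundles of $g_j$ and $g$ isometrically,
using the positive square root of $g^{-1}g_j$. The spin connections then converge
smoothly on compact sets. By \eqref{bounds} and Rellich's theorem, a subsequence of
$\psi_{j,i}$ converges in $L^2_{\mathrm{loc}}(M\setminus\{p\})$ to a $g$-parallel
spinor $\psi_i$. On the $g_0$-ball $B_\delta$ of radius $\delta$ around $p$,
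H\"older's inequality and \eqref{bounds} give
\[
\int_{B_\delta}|\psi_{j,i}|^2\,dv_{g_j}
\leq C\operatorname{vol}(B_\delta)^{1/4}\leq C\delta^2 .
\]
Thus no mass is lost at $p$, and $\psi_1,\psi_2,\psi_3$ are orthonormal in $L^2$.
Lemma \ref{triality} gives $b_2(M)\geq3$, contrary to Proposition \ref{topology}.
This proves the first claim.

If $R_{g_j}\geq-C$ along a subsequence, then $\varepsilon_j\to0$ along it by
dominated convergence, because $R_{g_j}\to0$ on $M\setminus\{p\}$. So the second
claim follows from the first.
\end{proof}

For $k=24$ we obtain a statement that requires neither \eqref{UE} nor convergence.
It uses the following estimate of Gromov and Gallot \cite{Ga}. There is
$\varepsilon(n)>0$ such that every closed spin $n$-manifold with
$\ric\cdot\diam^2\geq-\varepsilon(n)$ has $|\Ah|\leq 2^{n/2}$.

\begin{thm}\label{almost}
The closed $8$-manifold $M_{24}$ has a uniformly Euclidean metric that is smooth and
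Ricci-flat outside $24$ points. No smooth manifold homeomorphic to it has a smooth
metric with $\ric\cdot\diam^2\geq-\varepsilon(8)$.
\end{thm}

\begin{proof}
The metric is given by Proposition \ref{metric}. By Proposition \ref{topology} and
Novikov's theorem, any smooth manifold homeomorphic to $M_{24}$ is spin and has
$|\Ah|=26>2^4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Appendix: Computing the signature}
%%%%%%%%%%%%%%%%%%%%%%%%%%

We evaluate the sum in Theorem \ref{brieskorn} (iii) for $a=(2,3,5,7,12)$. The set
$I_a$ has $1\cdot2\cdot4\cdot6\cdot11=528$ elements. We have $s(j)\geq529/420>1$, and
the involution $j\mapsto a-j$ replaces $s$ by $5-s$. Hence all values of $s$ lie in
$(1,4)$, and none is an integer. If $N$ of them lie in $(1,2)$, then $N$ lie in
$(3,4)$ and the rest lie in $(2,3)$. Therefore
\[
\sign F_a=(528-2N)-2N=528-4N .
\]

Since $j_0=1$, we can write
\[
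s(j)=\frac{\kappa}{12}+\frac{v}{35},\qquad \kappa=6+4j_1+j_4,\qquad v=7j_2+5j_3 .
\]
The number $\kappa$ runs through $11,\dots,21$ for $j_1=1$, and through
$15,\dots,25$ for $j_1=2$. The number $v$ takes each of the following $24$ values
once:
\begin{align*}
&12,\ 17,\ 19,\ 22,\ 24,\ 26,\ 27,\ 29,\ 31,\ 32,\ 33,\ 34,\\
&36,\ 37,\ 38,\ 39,\ 41,\ 43,\ 44,\ 46,\ 48,\ 51,\ 53,\ 58 .
\end{align*}
The condition $s<2$ reads $v<35(24-\kappa)/12$. It has no solution for
$\kappa\geq20$. The remaining cases are listed in the table.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|c|c|c|c|c|}
\hline
$\kappa$ & 11&12&13&14&15&16&17&18&19\\ \hline
multiplicity of $\kappa$ & 1&1&1&1&2&2&2&2&2\\ \hline
largest integer below $35(24-\kappa)/12$ & 37&34&32&29&26&23&20&17&14\\ \hline
number of admissible $v$ & 14&12&10&8&6&4&3&2&1\\ \hline
\end{tabular}
\end{center}
\medskip

We find $N=(14+12+10+8)+2\,(6+4+3+2+1)=76$, and so
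\[
\sign F_a=528-304=224 .
\]

\end{document}
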